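\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\reg}{reg}
\newcommand{\db}{\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}

\title{\huge\bf Degenerating K\"ahler metrics, decomposition theorem and spectral convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $f:M\to Y$ be an arbitrary holomorphic map between complex projective manifolds with K\"ahler forms $\omega_M$ and $\omega_Y$. We determine, in every bidegree $(p,q)$, the limit as $s\to0$ of the spectrum of the Hodge--Kodaira Laplacian of $f^*\omega_Y+s\omega_M$. The limit operator has one summand for each support in the decomposition theorem for $f$: the $L^2$ Laplacian of that subvariety, with coefficients in the variation of Hodge structure that it carries. We prove convergence of the eigenvalues, of the densities of the eigenforms and of the heat traces. No assumption is made on the singularities of $f$ or of its image. For a resolution of a projective variety, the limit is the spectrum of the variety in all bidegrees if and only if the resolution is small.
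\end{abstract}

\tableofcontents

\section*{Introduction}

When the metric of a closed manifold degenerates, one would like to name an operator on the limit space whose eigenvalues are the limits of those of the Laplacian. For functions this has been done in great generality. See \cite{KuSh}, and \cite{Yos}, \cite{Cao} for degenerations of complex manifolds. For differential forms the known answers usually rest on a geometric model, such as a fibre bundle \cite{MaMe}, \cite{Dai}, \cite{For}, a collapse with bounded curvature \cite{Lott}, or an isolated conical singularity \cite{AnTa}.

An exception is the theorem of Bei \cite{Bei}. It applies to Hermitian metrics on a resolution of a variety of dimension $m$ which degenerate to the pull-back of the metric of the variety. Whatever the singularities, the spectrum on $(m,0)$-forms converges to the spectrum of the regular part. The later paper \cite{Bei2} deals with $(m,q)$-forms and isolated singularities. These arguments use that the $L^2$ norm of an $(m,q)$-form is monotone in the metric, which is false in a general bidegree. As explained in \cite{Bei}, in a general bidegree one did not even have a candidate limit operator with discrete spectrum.

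In this paper we work in the following setting. Let $M$ and $Y$ be complex projective manifolds, with $M$ of pure dimension $m$. Let $\omega_M$ and $\omega_Y$ be K\"ahler forms on them, let $f:M\to Y$ be a holomorphic map, and set $X:=f(M)$. For $s\in(0,1]$ let $g_s$ be the metric with K\"ahler form
$$\omega_s:=f^*\omega_Y+s\,\omega_M$$
and let $\Delta_s=2\Delta_{\db,s}$ be its Hodge Laplacian. If $f$ resolves the singularities of $X$, this is, up to scale, the K\"ahler case of the family of examples that concludes \cite{Bei}. If $\dim X<m$, it is an adiabatic limit with arbitrary singular fibres. The question is:\medskip

\noindent\emph{Do the eigenvalues of $\Delta_s$ on $(p,q)$-forms converge as $s\to0$, and which operator has the limits as its eigenvalues?}\medskip

The Laplacian of $X$ is in general the wrong answer, already for the blow-up of a smooth submanifold. The right one comes from the decomposition theorem of Beilinson, Bernstein, Deligne and Gabber \cite{BBD}:
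\begin{equation}\label{dec}
Rf_*\C_M\simeq\bigoplus_{Z\in\cZ}\bigoplus_{\ell}IC_Z(V^\ell_Z)[-\ell].
\end{equation}
Here $\cZ$ is a finite set of irreducible subvarieties of $X$, called the supports. Each $V_Z=\bigoplus_\ell V_Z^\ell$ is a nonzero graded local system on a smooth Zariski open set $Z^\circ\subset Z$. We normalize $IC_Z(V)$ so that it restricts to $V$, in degree zero, on $Z^\circ$. The local system $V_Z^\ell$ is a variation of Hodge structure of weight $\ell$, and $\omega_M$ gives it a Hodge metric.

Endow $Z^\circ$ with the metric $\omega_Y|_{Z^\circ}$, which is usually incomplete. Let $d_{\max}$ be the maximal extension of the de Rham differential on $L^2\Omega(Z^\circ,V_Z)$, and put
$$\Delta_Z:=(d_{\max}+d_{\max}^*)^2,\qquad \Delta_0:=\bigoplus_{Z\in\cZ}\Delta_Z .$$
If $Z$ is a point, $\Delta_Z$ is the zero operator on $V_Z$. The bidegree of a $V_Z$-valued form is the sum of its type as a form and of its Hodge type in $V_Z$.

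\begin{teo}\label{main}
The operator $\Delta_0$ preserves the bidegree and has entirely discrete spectrum. Fix $(p,q)$, and for $s\in[0,1]$ let $\lambda_1(s)\le\lambda_2(s)\le\dots$ be the eigenvalues of $\Delta_s$ in bidegree $(p,q)$. If the list for $s=0$ is finite, complete it by $+\infty$. Then
$$\lim_{s\to0}\lambda_k(s)=\lambda_k(0)\quad\text{for every }k,$$
and the kernel of $\Delta_0$ in bidegree $(p,q)$ has dimension $h^{p,q}(M)$.

Moreover let $s_j\to0$ and let $\{\eta_k(s_j)\}_k$ be corresponding orthonormal bases of eigenforms. After passing to a subsequence, there is an orthonormal basis $\eta_k=(\eta_{k,Z})_{Z\in\cZ}$ of eigenforms of $\Delta_0$ of bidegree $(p,q)$, with eigenvalues $\lambda_k(0)$, such that
$$\lim_{j\to\infty}\int_M(\varphi\circ f)\,\langle\eta_k(s_j),\eta_l(s_j)\rangle\dvol_{g_{s_j}}=\sum_{Z\in\cZ}\int_{Z^\circ}\varphi\,\langle\eta_{k,Z},\eta_{l,Z}\rangle\dvol_Z$$
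for all $\varphi\in C(Y)$ and all $k,l$ with $\lambda_k(0),\lambda_l(0)<\infty$.
\end{teo}

Thus the decomposition theorem holds for the whole spectrum, and its usual consequence for $H^*(M)$ is the part that concerns the eigenvalue zero. Every support of positive dimension produces infinitely many eigenvalues, whose eigenforms concentrate over it. The second main result concerns heat traces and zeta functions. We denote the restriction to bidegree $(p,q)$ by a superscript.

\begin{teo}\label{heat}
For every $(p,q)$, every $\varphi\in C(Y)$ and every $t_0>0$,
$$\lim_{s\to0}\ \sup_{t\ge t_0}\Big|\Tr\big((\varphi\circ f)e^{-t\Delta_s^{p,q}}\big)-\sum_{Z\in\cZ}\Tr\big(\varphi\, e^{-t\Delta_Z^{p,q}}\big)\Big|=0 .$$
The zeta function of $\Delta_s^{p,q}$ converges to that of $\Delta_0^{p,q}$, uniformly on some right half-plane.
\end{teo}

The proof is an induction on $m$. Mostowski's Lipschitz stratification \cite{Mos}, applied to a cone over $M$, shows that away from finitely many fibres $(M,g_s)$ is locally a product, up to a bi-Lipschitz distortion independent of $s$. At the remaining fibres we use no model. Instead, an eigenvalue whose eigenform concentrates at such a fibre must vary like $1/s$, and so it cannot converge to anything finite unless it is identically zero. On the level of cohomology, the limit of the classes $[f^*\omega_Y+s\omega_M]$ was studied by de Cataldo and Migliorini \cite{dCM}. We use their results and the decomposition theorem as inputs.

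To identify the limit we also need to know that $d_{\min}=d_{\max}$ on $L^2\Omega(Z^\circ,V_Z)$ and that this complex computes intersection cohomology. For constant coefficients these are the questions raised in \cite{CGM} and \cite{GrLe}. See \cite{Ohs}, the results for isolated singularities in \cite{PaSt} and \cite{GrLe}, and \cite{ShZh} for complete metrics. We know of no published version that covers our needs, so these auxiliary facts are proved within the induction. The weighted estimate used for them draws on three known devices: the identity of Donnelly and Fefferman \cite{DoFe} in the form used in \cite{PaSt}, the splitting of a flat connection familiar from Higgs bundles \cite{Sim}, and H\"ormander's use of three weights \cite{Hor}.

The paper has four sections. The first collects the geometric background and constructs the uniform product structures. The second defines the limit of a sequence of de Rham complexes. The third proves the two theorems, and the fourth gives examples and applications.

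We end with a remark on the scope of the results. The hypotheses of \cite{Bei} allow non-K\"ahler metrics and more general paths, whereas the K\"ahler identities are essential here. Also, we do not determine the best half-plane in Th. \ref{heat}.

\section{Background material}

We write $D=d+d^*$ and we identify a form with exterior multiplication by it. The letter $C$ denotes constants that do not depend on $s$. We shall often use the following fact \cite{Dod}: if $\kappa^{-1}g\le g'\le\kappa g$, then corresponding eigenvalues of the two Hodge Laplacians differ by a factor at most $\kappa^{c}$, where $c$ depends only on the dimension. Different choices of $\omega_M$ and $\omega_Y$ give families $g_s$ that are quasi-isometric uniformly in $s$.

Let $(M,\omega)$ be a compact K\"ahler manifold, with Lefschetz operators $L$ and $\Lambda$. For a smooth real function $\varphi$ put $\theta=\partial\varphi$, $\bar\theta=\db\varphi$ and $R_\varphi=[\Lambda,i\partial\db\varphi]$. The identities $[\Lambda,\partial]=i\db^*$ and $[\Lambda,\bar\theta]=i\theta^*$ give $R_\varphi=-\{\db^*,\bar\theta\}-\{\partial,\theta^*\}$. That is,
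\begin{equation}\label{DF}
\langle R_\varphi v,v\rangle=-\mathrm{Re}\big(\langle\db v,\bar\theta v\rangle+\langle\db^*v,\bar\theta^*v\rangle+\langle\partial v,\theta v\rangle+\langle\partial^*v,\theta^*v\rangle\big).
\end{equation}
In particular
\begin{equation}\label{DF2}
|\langle R_\varphi v,v\rangle|\le C\sup|d\varphi|\,\|v\|\,\|Dv\| .
\end{equation}

\begin{lemma}\label{variation}
Let $\omega_\tau$ be a real analytic family of K\"ahler forms on $M$. Let $\mu_1\le\mu_2\le\dots$ be the positive eigenvalues of $d^*d$ on forms of all degrees. They are locally Lipschitz in $\tau$. For $\tau$ outside a countable set there are orthonormal eigenforms $u_\alpha$ of pure degree such that, with $v_\alpha=du_\alpha/\sqrt{\mu_\alpha}$,
$$\dot\mu_\alpha/\mu_\alpha=\langle[\Lambda,\dot\omega]v_\alpha,v_\alpha\rangle-\langle[\Lambda,\dot\omega]u_\alpha,u_\alpha\rangle .$$
\end{lemma}

\begin{proof}
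The Lipschitz property follows from \cite{Dod}. By Rellich's theorem \cite[Ch. VII]{Kato}, the eigenvalues and an orthonormal eigenbasis of the Laplacian can be arranged in analytic branches. On a positive branch the projection $d^*d/\mu$ onto coexact forms is analytic, so the same holds for $d^*d$. In a unitary frame that diagonalizes $\dot\omega$ one sees that $\frac{d}{d\tau}\|u\|^2=\langle[\Lambda,\dot\omega]u,u\rangle$ for a fixed form $u$. Now differentiate $\mu\|u\|^2=\|du\|^2$ along a branch. The terms containing $\dot u$ cancel.
\end{proof}

A \emph{Hodge--Lefschetz structure} of dimension $m$ is a finite dimensional space $V=\bigoplus V^{p,q}$ with a conjugation, an operator $L$ of type $(1,1)$ and a pairing $Q:V^\ell\times V^{2m-\ell}\to\C$. These are required to have the formal properties of the cohomology of a compact K\"ahler $m$-fold, including hard Lefschetz. Define $*$ by Weil's formula: for $c$ primitive of type $(p,q)$ and $\ell=p+q$,
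$$*L^ac=(-1)^{\ell(\ell+1)/2}\,i^{p-q}\frac{a!}{(m-\ell-a)!}L^{m-\ell-a}c .$$
The structure is \emph{polarized} if
\begin{equation}\label{Weil}
\langle c,c'\rangle:=Q(c,*\overline{c'})
\end{equation}
is an inner product, which is then called the Hodge metric. The same formula gives the $L^2$ product of forms on a K\"ahler manifold. The graded tensor product of polarized structures is polarized, and its Hodge metric is the tensor product metric. By the representation theory of $\mathfrak{sl}_2$,
\begin{equation}\label{rigid}
\text{an endomorphism of $V$ of negative degree that commutes with $L$ is zero.}
\end{equation}

Next we describe the summands of \eqref{dec}, following \cite[\S2.1]{dCM}; see also \cite{Sai}. Fix an algebraic Whitney stratification of $X$ adapted to $f$, such that the $Z^\circ$ are strata. For $y\in Y$ and a small ball $U$ around $y$, set
$$W_y:=\mathrm{im}\big(H_c^*(f^{-1}U)\to H^*(M)\big),\qquad V_y:=\mathrm{im}\big(H_c^*(f^{-1}U)\to H^*(f^{-1}(y))\big).$$
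If $\dim Z>0$, then $H^k_c(U,IC_Z)$ vanishes for $k\le\dim Z$ and the stalks of $IC_Z$ vanish in degrees $k\geq\dim Z$. Hence $V_y$ is the summand of \eqref{dec} with support $\{y\}$, and it is zero if there is no such summand. By \cite{Del}, $W_y$ is a Hodge substructure of $H^*(M)$ and the restriction $W_y\to V_y$ is a morphism of Hodge structures. By Poincar\'e duality its kernel is the radical of the intersection form on $W_y$. So $V_y$ inherits a bigrading, a nondegenerate pairing $Q$ and the operator $L_V=[\omega_M]$.

Let now $Z\in\cZ$ have dimension $n>0$, let $y\in Z^\circ$, and embed $Y$ in $\mathbb{P}^N$. Let $M'$ be the preimage of a linear subspace of codimension $n$ through $y$ that is transverse to $Z^\circ$ at $y$ and to $f$. The fibre of $V_Z$ at $y$ is the subspace $V_y\subset H^*(f^{-1}(y))$ formed with the map $M'\to Y$. This subspace and its structures do not depend on $M'$. The pairing $Q$ and the operator $L_V$ are flat, and the bigrading varies smoothly. These data form a polarized Hodge--Lefschetz structure of dimension $m-n$. For an ample class this is in \cite[\S2.1]{dCM}; for an arbitrary K\"ahler class it is part of Th. \ref{limit} below.

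We equip $L^2\Omega(Z^\circ,V_Z)$ with $L=\omega_Y|_{Z^\circ}+L_V$ and with the pairing $Q$ obtained by integration. Then \eqref{Weil} holds on it. We write $d^t$ for the formal adjoint of $d$. We write $\cL_Z$ for the complex of sheaves on $Y$ of $V_Z$-valued forms $u$ such that $u$ and $du$ are square integrable locally on $Y$. It is graded by the \emph{form degree}, and $\cL_Z=\bigoplus_\ell\cL_Z^\ell$ according to the coefficients. In a complex manifold, a nowhere dense analytic subset has zero capacity. So a smooth compactly supported form is a limit, in the graph norm of $d$ or of $d^t$, of forms that vanish near such a subset. In particular $d_{\min}$ and $d_{\max}$ do not change when $Z^\circ$ is shrunk.

The rest of this section concerns the Lipschitz geometry of $(M,g_s)$. We work in affine charts $\C^N\subset\mathbb{P}^N$ with coordinate $z$. Mostowski's theorem \cite{Mos}, in the form given by Parusi\'nski \cite[Prop. 1.5]{Par}, \cite{Par2}, is the following.\medskip

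\noindent\emph{A germ of complex analytic set $W$ has a finite complex analytic Whitney stratification, compatible with finitely many given analytic subsets, whose skeleta $W^k$ have this property. If $W^{k-1}\subset E\subset W^k$, then a vector field on $E$ that is tangent to the strata, with Lipschitz constant and supremum at most $1$, extends to a $C$-Lipschitz field on $W$ that is tangent to the strata.}\medskip

\begin{defi}
Given a stratification of an open part of $X$, a \emph{tame field} consists of a Lipschitz vector field $\xi$ on $X$, tangent to the strata and compactly supported in that part, and of Lipschitz vector fields $\xi_s$ on $M$, defined for small $s$. We require that
$$|\xi_s|_{\omega_M}\le C,\qquad |f_*\xi_s-\xi\circ f|\le C\sqrt s,$$
and that the time $\tau$ flow of $\xi_s$ be $Ce^{C|\tau|}$-Lipschitz for $g_s$.
\end{defi}

The flow of $\xi$ preserves the strata. By Gronwall's inequality, $f$ intertwines the two flows up to an error $O(\sqrt s)$ on bounded time intervals. Note also that $|\xi_s|_{g_s}\le C$.

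\begin{prop}\label{fields}
Near each of its points, $X$ has a finite complex analytic stratification, finer than the fixed one, with the following properties.
\begin{enumerate}
\item Let $y$ lie in a stratum $S$ of dimension $n>0$. Let $\pi:\C^N\to\C^n=\mathbb{R}^{2n}$ be a complex affine map with $\pi(y)=0$ that is a local isomorphism on $S$ at $y$. Then there are tame fields $\xi^1,\dots,\xi^{2n}$ with $\pi_*f_*\xi^a_s=\partial/\partial x_a$ over a fixed neighborhood of $y$.
\item Let $\{y\}$ be a stratum and let $r=|z-y|$. Then there is a tame field with $\xi(y)=0$ and $\xi r\ge r/2$ near $y$.
\end{enumerate}
\end{prop}

\begin{proof}
Embed $M$ in $\mathbb{P}(\C^e)$ and consider the algebraic set
$$W:=\{(f(x),v):x\in M,\ v\in\C^e\text{ lies on the line }x\}\subset Y\times\C^e .$$
It contains $X=X\times\{0\}$, and $W\setminus X$ is a smooth $\C^*$-bundle over $M$. Apply Mostowski's theorem to $W$, compatibly with $X$ and with the closures of its strata.

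Let $\hat\xi=(\xi',\xi'')$ be a Lipschitz field on $W$ that is tangent to the strata. Average it under $v\mapsto e^{i\vartheta}v$ and multiply it by a cut-off function of $z$. The averaging does not change its restriction $\xi$ to $X$, and the field remains tangent to the manifold $W\setminus X$. Since $\xi''$ vanishes on $X$, we have $|\xi''|\le C|v|$. Let $\xi_s$ be the projection to $M$ of the restriction of $\hat\xi$ to $\{|v|^2=s\}$. The two inequalities in the definition of a tame field are then clear.

To control the flow, use the embedding $x\mapsto(f(x),vv^*/|v|)$, where $v\in x$ and $|v|^2=s$. It induces a metric uniformly equivalent to $g_s$. It carries $\xi_s$ to $(\xi',a(v)\xi'')$, where $a(v)$ is a linear map that is smooth and homogeneous of degree zero in $v\neq0$. Because $|\xi''|\le C|v|$, this field is Lipschitz uniformly in $s$. Gronwall's inequality gives the bound on the flow. Thus every $\hat\xi$ yields a tame field.

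For the first statement, extend a real basis of $T_yS$, together with the value zero on the lower skeleton, to fields $\hat\xi^a$, and average them. The matrix $(\pi_*\hat\xi^a)$ is Lipschitz, circle invariant and invertible near $y$. Recombine the fields by its inverse.

For the second statement take $y=0$ and fix a small $\epsilon>0$. Given $w\in W\setminus\{0\}$ near $0$, put $\delta_k=\dist(w,W^k)$, so that $\delta_0=|w|$ and $\delta_{m+1}=0$. Let $k\ge1$ be the first index with $\delta_k\le\epsilon\delta_{k-1}$. Then $\delta_{k-1}\ge\epsilon^m|w|$. Let $w'$ be a point of $W^k$ nearest to $w$, and let $w''$ be the orthogonal projection of the vector $w'$ to the tangent space of its stratum. Whitney's condition (b) gives $|w''-w'|\le\epsilon|w|$ if $|w|$ is small.

Extend the field that equals $0$ on $W^{k-1}$ and $w''$ at $w'$. The extension $\hat\xi^w$ has Lipschitz constant at most $C|w|/\delta_{k-1}\le C\epsilon^{-m}$. It satisfies $|\hat\xi^w(w)-w|\le C\epsilon|w|$, with $C$ independent of $\epsilon$. For $\epsilon$ small we get $\mathrm{Re}\langle\hat\xi^w(\zeta),\zeta\rangle\ge|\zeta|^2/2$ whenever $|\zeta-w|\le c|w|$, with $c>0$ independent of $w$. Patch these fields by a partition of unity of bounded multiplicity whose gradients are $O(1/|w|)$. Since $\hat\xi^w=O(|w|)$ on the relevant ball, the result is Lipschitz.
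\end{proof}

We cover $X$ by finitely many such neighborhoods, whose strata we call \emph{local strata}. We let $F$ be the finite set of all zero-dimensional local strata. It contains the zero-dimensional supports, and it does not depend on $\omega_M$ or $\omega_Y$.

\begin{cor}\label{product}
In the situation of Prop. \ref{fields}(1) there are an open cube $I\subset\C^n$ centered at $0$, a neighborhood $U'$ of $y$ in $X\cap\pi^{-1}(0)$, and a stratum preserving bi-Lipschitz map $\Phi$ of $I\times U'$ onto a neighborhood $U$ of $y$ in $X$. There are also open embeddings $\Phi_s:I\times f^{-1}(U')\to M$ such that:
\begin{enumerate}
\item $\pi f\Phi_s(x,\cdot)=x$, and $\Phi_s$ is locally bi-Lipschitz from $|dx|^2+g_s$ to $g_s$, uniformly in $s$;
\item $f\circ\Phi_s\to\Phi\circ(\mathrm{id}\times f)$ uniformly, and for every compact $K\subset U$ the image of $\Phi_s$ contains $f^{-1}(K)$ when $s$ is small;
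\item $\Phi_s^*(s\omega_M)=\mathrm{pr}_2^*(s\omega_M)+d\beta_s$ with $\sup|\beta_s|=O(\sqrt s)$.
\end{enumerate}
\end{cor}

\begin{proof}
Follow $\xi^1_s$ for time $x_1$, then $\xi^2_s$ for time $x_2$, and so on. The inverse is obtained by undoing the flows in the opposite order. Define $\Phi$ in the same way from the $\xi^a$. This gives the first two properties. Undoing the flows one at a time is also a uniformly Lipschitz homotopy from $\Phi_s$ to $\mathrm{pr}_2$, whose velocity is always a bounded multiple of some $\xi_s^a$. The contraction of $s\omega_M$ with $\xi^a_s$ has $g_s$-norm at most $C\sqrt s\,|\xi^a_s|_{\omega_M}$. The homotopy formula gives the third property.
\end{proof}

\section{Functional analytic prerequisites}

In the theory of Kuwae and Shioya \cite{KuSh}, used in \cite{Bei}, the limit Hilbert space is given in advance. Here it has to be found, so we first construct it as an ultralimit. Fix a sequence $s_j\to0$ and a free ultrafilter $\mathcal U$ on $\mathbb N$. Limits in $j$ are taken along $\mathcal U$ unless we say otherwise. A bounded function of $s$ that has the same limit for all choices of $(s_j)$ and $\mathcal U$ converges as $s\to0$.

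Let $\mathbf H$ be the Hilbert space of classes $[u_j]$ of bounded sequences $u_j\in L^2\Omega(M,g_{s_j})$, with norm $\lim\|u_j\|$. Let $\Pi_s^\lambda$ be the spectral projection of $\Delta_s$ for $[0,\lambda]$. Set
$$H^\lambda:=\{[\Pi^\lambda_{s_j}u_j]\},\qquad H:=\overline{\textstyle\bigcup_\lambda H^\lambda},$$
and let $P:\mathbf H\to H$ be the orthogonal projection. The operators $\partial$, $\db$, their adjoints, $L$, $\Lambda$, $*$, the conjugation and the bigrading act termwise on each $H^\lambda$. They are bounded there and satisfy the K\"ahler identities. Taking closures we obtain a Hilbert complex $(H,d)$, the \emph{limit complex}, with self-adjoint operators $D$ and $\Delta=D^2$.

By construction, $\Delta$ has discrete spectrum if and only if $\lim\rk\Pi^\lambda_{s_j}<\infty$ for every $\lambda$. In that case its eigenvalues in each bidegree are the finite limits of the eigenvalues of $\Delta_{s_j}$. The classes of the corresponding eigenforms are an orthonormal eigenbasis.

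\begin{defi}
A sequence $u_j$ in the domain of $d$ is \emph{admissible} if $\|u_j\|+\|du_j\|$ is bounded. An admissible sequence is \emph{negligible} if $u_j=a_j+db_j$ with $\lim(\|a_j\|+\|b_j\|)=0$.
\end{defi}

\begin{prop}\label{admissible}
If $u_j$ is admissible, then $P[u_j]\in\Dom(d)$ and $dP[u_j]=P[du_j]$. Moreover $P[u_j]=0$ if and only if $u_j$ is negligible. Every $u\in\Dom(d)$ has an admissible representative with $[u_j]=u$ and $[du_j]=du$.
\end{prop}

\begin{proof}
The first claim holds because $\Pi^\lambda_s$ commutes with $d$. If $u_j$ is negligible, then $\Pi_{s_j}^\lambda u_j\to0$ for every $\lambda$, so $P[u_j]=0$. Conversely, the Hodge decomposition gives $u_j=a_j+db_j$ with
$$\|a_j\|+\|b_j\|\le\|\Pi^\lambda_{s_j}u_j\|+\lambda^{-1/2}(\|u_j\|+\|du_j\|).$$
If $P[u_j]=0$, the infimum of the left side over all decompositions therefore tends to zero. Finally, the pairs $([u_j],[du_j])$ form a closed subspace of $\mathbf H\oplus\mathbf H$, which contains the graph of $d$ on each $H^\lambda$.
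\end{proof}

So $\Dom(d)$ is the space of admissible sequences modulo negligible ones. The norm of $u$ in $H$ is the least value of $\lim\|u_j\|$ among its representatives. We draw three consequences.

First, let $T_j$ be operators that preserve the domain of $d$. Suppose that $T_j$ and its graded commutator with $d$ are bounded uniformly in $j$. Then $T_j$ preserves admissible and negligible sequences. It therefore induces a bounded operator on $H$, namely $P[T_j]$, and this is compatible with composition. This applies to $s\omega_M$, to $f^*\alpha$ for a smooth form $\alpha$ on $Y$, and to the pull-backs and homotopy operators defined by tame fields. We denote the operator induced by $f^*\alpha$ simply by $\alpha$. With this convention \eqref{DF} and \eqref{DF2} pass to the limit: they hold for $\varphi\in C^\infty(Y)$ and $v\in H^\lambda$, hence for all $v\in\Dom(D)$.

Second, for a real Lipschitz function $\varphi$ on $Y$ we get $P\varphi^2P=(P\varphi P)^2$, so $\varphi$ commutes with $P$. Hence $H$ carries a $*$-representation of $C(X)$, which extends to bounded Borel functions. It commutes with $L$, $\Lambda$, $*$ and the bigrading. We write $1_E$ for the projection associated with a Borel set $E$, and we can speak of the support of an element of $H$. Localizing $\Dom(d)$ by smooth cut-off functions gives a complex of fine sheaves $\cL$ on $Y$.

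Third, by Stokes' theorem, $Q(P[u_j],P[v_j]):=\lim\int_Mu_j\wedge v_j$ is well defined for admissible sequences. Formula \eqref{Weil} holds on $H$.

The topological vector space $H$, the operator $d$, the degree, the pairing $Q$ and the action of forms on $Y$ depend only on the uniform quasi-isometry class of $g_s$. They are also local. Indeed, an element supported in a compact set $K$ has representatives supported over any neighborhood of $K$. Negligibility can be tested over the same neighborhood, because
\begin{equation}\label{cut}
\chi(a+db)=(\chi a-d\chi\wedge b)+d(\chi b).
\end{equation}
We shall use that pull-back by a bi-Lipschitz map preserves the domain of $d$ and commutes with $d$.

\section{Spectral convergence for degenerating K\"ahler metrics}

Th. \ref{main} will follow from a description of the limit complex. We state it in a form that is suited to induction.

\begin{defi}
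Let $y\in Y$ and $c\in V_y^\ell$. A \emph{concentrating family} for $c$ is a family of closed $\ell$-forms $c_s$, defined for small $s$ and bounded in $L^2\Omega(M,g_s)$, such that $f(\supp c_s)$ shrinks to $y$ and the class of $c_s$ restricts to $s^{(\ell-m)/2}c$ on $f^{-1}(y)$.
\end{defi}

\begin{teo}\label{limit}
The following statements hold for all $f$, $\omega_M$, $\omega_Y$, $(s_j)$ and $\mathcal U$.
\begin{enumerate}
\item For each $Z\in\cZ$ the structure $V_Z$ is polarized, $d_{\min}=d_{\max}$ on $L^2\Omega(Z^\circ,V_Z)$, the operator $\Delta_Z$ has discrete spectrum, and $\cL^\ell_Z\simeq IC_Z(V_Z^\ell)$.
\item There is a unitary map $\iota:\bigoplus_{Z}L^2\Omega(Z^\circ,V_Z)\to H$ that respects $d$, $L$, $Q$, the conjugation, the bigrading and the action of $C(Y)$.
\item Every $c\in V^\ell_y$ has a concentrating family, and $\iota c=P[c_{s_j}]$ for every such family.
\item The first positive eigenvalue of $\Delta_s$ has a positive lower bound on $(0,1]$.
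\end{enumerate}
\end{teo}

The theorem is trivial for $m=0$. From now on we assume it in all dimensions smaller than $m$. We put $H_+=1_{Y\setminus F}H$ and $H_F=1_FH$, and we let $\cZ_+$ be the set of supports of positive dimension. We begin away from $F$.

\begin{prop}\label{away}
There is a unitary map $\iota:\bigoplus_{Z\in\cZ_+}L^2\Omega(Z^\circ,V_Z)\to H_+$, whose definition does not involve the choice of $\omega_M$ and $\omega_Y$, with the following properties.
\begin{enumerate}
\item It respects $L$, $Q$, the conjugation, the bigrading and the action of smooth forms on $Y$.
\item On elements supported in $Y\setminus F$ we have $d=\bigoplus d_{\min}=\bigoplus d_{\max}$ and $d^*=\bigoplus d^t_{\min}=\bigoplus d^t_{\max}$.
\item $\cL_Z^\ell\simeq IC_Z(V_Z^\ell)$ on $Y\setminus F$.
\item A bounded subset of $\Dom(D)$ with supports in a fixed compact subset of $Y\setminus F$ is precompact in $H$.
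\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the local product.} Let $y\in X\setminus F$ lie in a local stratum $S$, of dimension $n>0$. Choose a generic $\pi$ as in Prop. \ref{fields}, and let $M^x$ be the preimage under $f$ of the projective closure of $\pi^{-1}(x)$. For $x=0$ the map $f$ is transverse to this linear space: away from $f^{-1}(y)$ by Bertini's theorem, and along $f^{-1}(y)$ by Prop. \ref{fields}. After shrinking $I$, every $M^x$ with $x\in I$ is thus a projective manifold of dimension $m-n$, to which Th. \ref{limit} applies. The fibres of $\pi$ are transverse to the strata near $y$. So near $y$ the supports for $M^x$ are the sets $Z\cap\pi^{-1}(x)$, with the restricted local systems.

Let $H'$ be the limit complex of $M^0$, and regard $I$ as a subset of a flat torus $\mathbb T$. By separation of variables, the limit complex of $\mathbb T\times M^0$ is the tensor product $\tilde H=L^2\Omega(\mathbb T)\hat\otimes H'$. It has discrete spectrum. By Cor. \ref{product} and Prop. \ref{admissible}, pull-back by $\Phi_{s_j}$ identifies the elements of $H$ with compact support in $U$ with the elements of $\tilde H$ with compact support in $I\times U'$. The two norms are equivalent. The identification respects $d$, $Q$, the degree, the conjugation and the forms pulled back from $I$. Through $\Phi$ it respects continuous functions, hence Borel functions. It also respects the action of $s\omega_M$, since $d\beta_{s_j}\wedge u_j=d(\beta_{s_j}\wedge u_j)+\beta_{s_j}\wedge du_j$ is negligible when $u_j$ is admissible.

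We deduce (4). Let $u^\nu$ tend weakly to zero in $\Dom(D)$, with supports in a compact subset of $U$. The Hodge decomposition of $\tilde H$ gives $u^\nu=a^\nu+db^\nu$ with $a^\nu,b^\nu\to0$ in norm. By \eqref{cut} the same holds in $H$. Then $\|u^\nu\|^2=\langle a^\nu,u^\nu\rangle+\langle b^\nu,d^*u^\nu\rangle\to0$. A partition of unity completes the argument.

Two more facts can be read off from $\tilde H$. The first uses that a tensor product of cores is a core, and that $\Phi$ preserves the strata. The second uses the Poincar\'e lemma in the variables of $I$.
\begin{itemize}
\item[(a)] Over $U$ the projections $1_{Z^\circ}$, $Z\in\cZ_+$, add up to the identity and commute with $d$. An element of $1_{Z^\circ}\Dom(d)$ with compact support in $U$ is a graph limit of elements with compact support in the union of the local strata that are open in $Z^\circ$.
\item[(b)] Over $U$ we have $1_{Z^\circ}\cL\simeq\bigoplus_\ell IC_Z(V_Z^\ell)[-\ell]$.
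\end{itemize}

\emph{Step 2: the part carried by $S$.} We may assume that $\Phi$ identifies $I\times\{y\}$ with $S\cap U$. Let $V=V_Z|_{S\cap U}$ if $S$ is open in some $Z^\circ$, and $V=0$ otherwise. By induction $1_{\{y\}}H'$ is the fibre of $V$ at $y$. We obtain an isomorphism
$$\iota_S:L^2\Omega(I,V)\to1_{S\cap U}H$$
of topological vector spaces, which commutes with $d$ on compactly supported elements. Explicitly, let $c$ be a flat section of $V$. Take a concentrating family for $c$ on $M^0$, pull it back to $I\times M^0$ and transport it by $\Phi_s$. Call the result $\tilde c_s$. Then
$$\iota_S(\alpha\otimes c)=P[f^*\pi^*\alpha\wedge\tilde c_{s_j}].$$
The form $\tilde c_s$ is closed, so its classes on the fibres over $S$ form a flat section. Hence its restriction to every $M^x$ is a concentrating family for $c(x)$.

The map $\iota_S$ respects $Q$ and the conjugation, and it carries $L_V$ to the action of $s\omega_M$. A smooth function $w$ that vanishes on $S$ acts by zero on $1_{S\cap U}H$, and therefore so does $dw=[d,w]$. So a form on $Y$ acts through its restriction to $S$. In particular $\iota_S$ respects $L$.

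We claim that $\iota_S$ respects the bigrading. We use the following observation. Let $R$ be a bounded endomorphism of $L^2\Omega(I,V)$ that preserves the total degree and commutes with forms and with $L_V$. Then $R=\sum_kR_k$, where $R_k$ is a bounded $k$-form with values in the endomorphisms of $V$ of degree $-k$. By \eqref{rigid},
\begin{equation}\label{R0}
R=R_0\in L^\infty(I,\End V).
\end{equation}
For $|\zeta|=1$, multiplication by $\zeta^p$ in bidegree $(p,q)$ defines an automorphism for each of the two bigradings. Apply \eqref{R0} to the quotient of these automorphisms. It then suffices to prove the following: if $\iota_Su$ has bidegree $(p,q)$, then the component $u_0$ of form degree zero lies in $V^{p,q}$ almost everywhere.

By density we may take $\iota_Su=1_SP[u_j]$, where the $u_j$ are smooth, admissible, of type $(p,q)$, and supported over a compact subset of $U$. Define sections $\gamma_j$ of $V$ and functions $N_j$ on $I$ by
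$$Q(\gamma_j(x),c)=\int_{M^x}u_j\wedge\tilde c_{s_j},\qquad N_j(x)=1+\|u_j|_{M^x}\|+\|du_j|_{M^x}\|,$$
where $c$ runs through a flat basis. Then $|\gamma_j|\le CN_j$. By Fubini's theorem $N_j$ is bounded in $L^2(I)$. Pairing with $\iota_S(\alpha\otimes c)$ for $\alpha$ of top degree shows that $\gamma_j$ tends weakly to $u_0$.

Fix $x$. The sequence $u_j|_{M^x}/N_j(x)$ is admissible and of type $(p,q)$. Apply parts (2) and (3) of Th. \ref{limit} to $M^x$, with an arbitrary free ultrafilter. They show that every limit point of $\gamma_j(x)/N_j(x)$ lies in $V_x^{p,q}$. So the bounded functions $\dist(\gamma_j,V^{p,q})/N_j$ tend to zero pointwise, in the ordinary sense. By dominated convergence and the Cauchy--Schwarz inequality, $\dist(\gamma_j,V^{p,q})\to0$ in $L^1(I)$. This proves the claim. Both inner products are given by \eqref{Weil}, so $\iota_S$ is unitary.

\emph{Step 3: gluing.} Let $\iota'$ be a second map of this kind, defined near a common point by other choices. By \eqref{R0}, $\iota_S^{-1}\iota'$ is a section of $\End V$. Let $\alpha$ be a form of top degree with small support, and let $\chi=1$ near that support. Integration along the $M^x$ gives
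$$Q\big(\iota_S(\alpha\otimes c),\iota'(\chi\otimes c')\big)=\lim\int_Mf^*\pi^*\alpha\wedge\tilde c_{s_j}\wedge\tilde c'_{s_j}=Q(c,c')\int_I\alpha .$$
Indeed, the integral over $M^x$ depends only on the class of $\tilde c'_{s_j}$ on the fibre of $f$ near which $\tilde c_{s_j}$ is supported. Hence $\iota'=\iota_S$. The local strata that are not open in some $Z^\circ$ carry no part of $H_+$. So the maps $\iota_S$ glue to a unitary map $\iota$ satisfying (1).

By (a), and by the remark on capacity in Section 1, we have $d=\bigoplus d_{\min}$ on elements supported in $Y\setminus F$. Conjugating by $*$ gives $d^*=\bigoplus d^t_{\min}$ on such elements. Taking adjoints, after inserting a cut-off function, gives the rest of (2). Finally, by (b), $\cL_Z^\ell$ is locally a direct summand of a sum of shifted intersection complexes of local systems on $Z^\circ$. Its perverse cohomology sheaves are therefore intersection complexes, determined by their restrictions to $Z^\circ$. Since $\cL_Z^\ell$ resolves $V_Z^\ell$ on $Z^\circ$, this proves (3).
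\end{proof}

We identify $L^2\Omega(Z^\circ,V_Z)$ with its image under $\iota$, and we turn to the points of $F$. The conclusions of Props. \ref{stokes}--\ref{points} below are invariant under a uniform quasi-isometry of the family $g_s$. Until the end of the proof of Prop. \ref{points} we may therefore assume:
\begin{equation}\label{aux}
[\omega_M]\text{ and }[\omega_Y]\text{ are integral, and }\omega_Y=i\partial\db t\text{ near }F .
\end{equation}
Here $t=|w|^2<1$, in holomorphic coordinates $w$ centered at each point of $F$. The last condition is achieved, without changing the class, by cutting off the higher order terms of a local potential.

Fix $A\ge4$ and $\eta>0$. Choose a smooth function $b:\mathbb R\to(0,A]$ that equals $A$ on $(-\infty,0]$, tends to zero at $+\infty$, and satisfies $|(1/b)'|\le\eta$. Let $\chi$ be a cut-off function supported in the coordinate balls and equal to $1$ near $F$. For $\nu\in\mathbb N$ put
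$$\varphi_\nu=\chi\int_0^{\log t}b(\tau+\nu)\,d\tau,\qquad\varrho_\nu=e^{\varphi_\nu/2A},$$
$$d_\nu v=e^{\varphi_\nu}d(e^{-\varphi_\nu}v),\qquad\delta_\nu v=\varrho_\nu^2e^{-\varphi_\nu}d^t(e^{\varphi_\nu}\varrho_\nu^{-2}v).$$
Then $\varphi_\nu\le0$, and $\varphi_\nu\to0$ in $C^1$ on compact subsets of $Y\setminus F$. Close to $F$, the function $\varrho_\nu$ is a constant multiple of $\sqrt t$.

\begin{prop}\label{key}
Let $Z\in\cZ_+$ have dimension $n$, and let $\eta$ be small in terms of $A$ and $m$. Let $v$ be a $V_Z$-valued form of form degree $k<n$ such that $v/\varrho_\nu$, $d_\nu v$ and $\delta_\nu v$ are square integrable. Then $v\in\Dom(D)\cap\Dom(d_{\min})$ and
$$\|Dv\|\le C\big(\|d_\nu v\|+\|\delta_\nu v\|+\|v\|\big),$$
with $C$ independent of $\nu$.
\end{prop}

\begin{proof}
Since $v/\sqrt t$ is square integrable, cutting off at $t=\epsilon$ produces errors that tend to zero with $\epsilon$. So it suffices to prove the estimate when $v$ vanishes near $F$. Then $v\in\Dom(D)\cap\Dom(d_{\min})$ by Prop. \ref{away}. Away from $F$ the forms $d\varphi_\nu$ are uniformly bounded, so we may also assume that $\chi=1$ on the support of $v$.

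Write $\varphi=\varphi_\nu$, $b=b(\log t+\nu)$ and $\theta=\partial\varphi$. Put $D'=\partial-\bar\theta$ and $D''=\db-\theta$, so that $d_\nu=D'+D''$. Here $\partial$ and $\db$ are the operators of $H$. From $\{\partial,\db^*\}=0$, $\{\theta^*,\bar\theta\}=0$ and \eqref{DF} we get
\begin{equation}\label{bochner}
\|d_\nu v\|^2+\|d_\nu^*v\|^2=\mathcal S+2\langle R_\varphi v,v\rangle,
\end{equation}
where $\mathcal S:=\|D'v\|^2+\|D'^*v\|^2+\|D''v\|^2+\|D''^*v\|^2$.

On $Z^\circ$ let $\varepsilon=\partial t/\sqrt t$, $\sigma=|\varepsilon|^2\le1$ and $\mathcal N=\varepsilon\varepsilon^*+\bar\varepsilon\bar\varepsilon^*$. Then $0\le\mathcal N\le2\sigma$ and $[\Lambda,i\varepsilon\bar\varepsilon]=\sigma-\mathcal N$. Since $t\,i\partial\db\varphi=b\,\omega_Y+(b'-b)\,i\varepsilon\bar\varepsilon$, in form degree $k<n$ we have
\begin{equation}\label{curv}
tR_\varphi=b(n-k)+(b'-b)(\sigma-\mathcal N)\ \ge\ b(1-\sigma+\mathcal N)-\eta b^2 .
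\end{equation}
Set
$$\mathcal P=\int\frac bt\langle(1-\sigma+\mathcal N)v,v\rangle,\qquad\mathcal R=\int\frac{b^2}t|v|^2,\qquad E^2=\mathcal S+\mathcal P .$$
We claim that
\begin{equation}\label{chain}
\|Dv\|^2+\mathcal R\le C_1E^2,
\end{equation}
where $C_1$ depends only on $A$ and $m$.

Since $\theta=b\varepsilon/\sqrt t$, we have $\|\theta^*v\|^2+\|\bar\theta^*v\|^2\le A\mathcal P$. Hence $\|\partial^*v\|$ and $\|\db^*v\|$ are $O(E)$ too. Let $v^p$ be the component of $v$ of holomorphic degree $p$, for the bigrading of $H$. The identities $\{\partial,\partial^*\}=\{\db,\db^*\}$ and $\{\theta,\theta^*\}=\{\bar\theta,\bar\theta^*\}$ give
$$\|\db v^p\|\le\|\partial v^p\|+O(E),\qquad\|\bar\theta v^p\|\le\|\theta v^p\|+O(E).$$
The components of $D'v$ and $D''v$ of holomorphic degree $p+1$ are $\partial v^p-\bar\theta v^{p+1}$ and $\db v^{p+1}-\theta v^p$. Therefore
$$\|\partial v^p\|+\|\theta v^p\|\le\|\partial v^{p+1}\|+\|\theta v^{p+1}\|+O(E).$$
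As $v^{m+1}=0$, descending induction shows that $\|\partial v\|$ and $\|\theta v\|$ are $O(E)$, and so is $\|Dv\|$. Writing $1=\sigma+(1-\sigma)$ gives $\mathcal R\le\|\theta v\|^2+\|\theta^*v\|^2+A\mathcal P$. This proves \eqref{chain}.

Finally $\delta_\nu=d_\nu^*+A^{-1}(\theta+\bar\theta)^*$, so $\|d_\nu^*v\|^2\le2\|\delta_\nu v\|^2+4A^{-1}\mathcal P$. Since $A\ge4$, \eqref{bochner} and \eqref{curv} yield
$$E^2\le\|d_\nu v\|^2+2\|\delta_\nu v\|^2+2\eta\mathcal R .$$
If $\eta\le1/(4C_1)$, the last term is absorbed by \eqref{chain}, and the estimate follows.
\end{proof}

\begin{prop}\label{stokes}
For each $Z\in\cZ_+$ we have $d_{\min}=d_{\max}$. The decomposition $H=H_+\oplus H_F$ reduces $d$, and $d=\bigoplus d_{\max}$ on $H_+$.
\end{prop}

\begin{proof}
We prove the first claim in form degree $k<n$ by induction on $k$. Let $u\in\Dom(d_{\max})$. Let $w_\nu$ minimize
$$\|e^{\varphi_\nu}\varrho_\nu^{-1}(u-dw)\|^2+\|e^{\varphi_\nu}\varrho_\nu^{-2}w\|^2$$
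among the $(k-1)$-forms for which this is finite. Put $v_\nu=e^{\varphi_\nu}(u-dw_\nu)$. The Euler--Lagrange equation is $\delta_\nu v_\nu=e^{\varphi_\nu}\varrho_\nu^{-2}w_\nu$. Comparison with $w=0$ gives $\|v_\nu/\varrho_\nu\|^2+\|\delta_\nu v_\nu\|^2\le\|u\|^2$. Moreover $\|d_\nu v_\nu\|\le\|du\|$.

By Prop. \ref{key}, $v_\nu$ is bounded in $\Dom(d_{\min})$. Passing to weak limits we get $u=v+dw$ with $v\in\Dom(d_{\min})$ and $w\in L^2$. Then $w\in\Dom(d_{\max})=\Dom(d_{\min})$ by induction. Hence $dw$ and $u$ lie in $\Dom(d_{\min})$. The degrees $k\ge n$ follow, because under $Q$ the transpose of $d_{\min}$ in degree $2n-1-k$ is $\pm d_{\max}$ in degree $k$, and conversely.

Since $d$ is closed, it extends $\bigoplus d_{\min}$. Let $u\in\Dom(d)$. Testing against smooth forms with compact support in $Z^\circ\setminus F$ shows that $1_{Y\setminus F}u$ lies in the domain of $\bigoplus d_{\max}$, with image $1_{Y\setminus F}du$. The remaining claims follow.
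\end{proof}

We now let the parameter vary. Let $\mu_\alpha(s)$ be the positive eigenvalues of $d^*d$ for $g_s$, and put $B_s=[f^*\omega_Y,\Lambda_s]$. On $k$-forms we have $[\Lambda_s,s\omega_M]=m-k+B_s$. So Lemma \ref{variation} becomes
\begin{equation}\label{flow}
s\,\mu_\alpha'/\mu_\alpha=-1+\langle B_sv_\alpha,v_\alpha\rangle-\langle B_su_\alpha,u_\alpha\rangle .
\end{equation}
If the eigenvalue stays bounded along $(s_j)$, then $u_\alpha$ and $v_\alpha$ define unit eigenvectors $u,v$ of $\Delta$. The right side of \eqref{flow} then tends to $-1+\langle Bv,v\rangle-\langle Bu,u\rangle$, where $B=[\omega_Y,\Lambda]$ on $H$. We have
\begin{equation}\label{B}
B=k-\dim Z\ \text{ on }L^2\Omega^k(Z^\circ,V_Z),\qquad B=0\ \text{ on }H_F .
\end{equation}
The first formula follows from Prop. \ref{away}. For the second, $1_{\{y\}}H$ reduces $d$ for $y\in F$, and a function $\varphi$ acts on it by a scalar. So $d\varphi=[d,\varphi]$ acts by zero, and hence so does $\omega_Y$.

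\begin{prop}\label{discrete}
The operator $\Delta$ has discrete spectrum, and $d=0$ on $H_F$.
\end{prop}

\begin{proof}
Let $v\in\Dom(D)$ be a $V_Z$-valued form of form degree $k<n=\dim Z$, supported near $F$. Take $\varphi=\sqrt{t+\epsilon}$. Its first two derivatives $b$, $b'$ with respect to $\log t$ satisfy $b=t/2\varphi$ and $b/2\le b'\le b$. The equality in \eqref{curv} gives $R_\varphi\ge1/4\varphi$. Since $|d\varphi|\le C$, letting $\epsilon\to0$ in \eqref{DF2} gives
$$\int t^{-1/2}|v|^2\le C\|v\|\,\|Dv\| .$$
Together with Prop. \ref{away}(4), this shows that $\Delta_Z$ has discrete spectrum in form degrees $k<n$. By $*$ the same holds for $k>n$. In form degree $n$ the positive spectrum comes from the two adjacent degrees. Hence
$$\Sigma:=\{0\}\cup\bigcup_{Z\in\cZ_+}\spec\Delta_Z$$
is a closed discrete set. It does not depend on $(s_j)$ or $\mathcal U$.

Let $J\subset(0,\infty)\setminus\Sigma$ be a compact interval. We claim that there is $s_J>0$ such that
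\begin{equation}\label{up}
s\mu'_\alpha(s)\le-\mu_\alpha(s)/2\quad\text{whenever }s<s_J,\ \mu_\alpha(s)\in J\text{ and \eqref{flow} holds.}
\end{equation}
Otherwise, form the limit complex along a sequence of counterexamples. The eigenvectors $u,v$ have their eigenvalue outside $\Sigma$, so they lie in $H_F$. By \eqref{B} the right side of \eqref{flow} tends to $-1$, which is a contradiction.

By \eqref{up}, as $s$ decreases below $s_J$, an eigenvalue can cross $J$ only upwards, and it cannot stay in $J$. So the number of eigenvalues below $J$ stays bounded. Since $J$ can be taken arbitrarily far out, $\Delta$ has discrete spectrum. It also follows that each $\mu_\alpha(s)$ has a limit in $\Sigma\cup\{\infty\}$ as $s\to0$.

Let $\lambda>0$, and let $e_+$ and $e_F$ be the multiplicities of $\lambda$ for $d^*d$ on $H_+$ and $H_F$. Their sum is the number of $\alpha$ with $\mu_\alpha(s)\to\lambda$. So $e_F$ is independent of $(s_j)$ and $\mathcal U$. Add \eqref{flow} over these $\alpha$. The sum tends to
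$$-(e_++e_F)+\Tr\big(B|_{\ker(dd^*-\lambda)}\big)-\Tr\big(B|_{\ker(d^*d-\lambda)}\big),$$
which equals $-e_F$ by \eqref{B}. Thus $s\frac d{ds}\sum\log\mu_\alpha\to-e_F$, while $\sum\log\mu_\alpha$ stays bounded as $s\to0$. Hence $e_F=0$.
\end{proof}

It remains to identify the finite dimensional space $H_F$. For this we first need the cohomology of the other summands.

\begin{prop}\label{IC}
For each $Z\in\cZ_+$ we have $\cL^\ell_Z\simeq IC_Z(V^\ell_Z)$ on $Y$.
\end{prop}

\begin{proof}
Let $n=\dim Z$ and let $\jmath:Y\setminus F\to Y$ be the inclusion. We first show that
\begin{equation}\label{quot}
\jmath_*\jmath^*\cL_Z/\cL_Z\ \text{ has no cohomology in form degrees }k<n .
\end{equation}
So let $y\in F$, and let $u$ be a section of $\cL_Z$ over $Y\setminus\{y\}$, of form degree $k<n$. Assume that $u$ vanishes outside a small ball and that $du\in L^2$. We must find $u'\in\Dom(d)$ such that $u-u'$ is exact on a punctured neighborhood of $y$.

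Take the tame field of Prop. \ref{fields}(2). Let $\mathsf T$ and $\mathsf h$ be the bounded operators on $H$ induced by the pull-back under its time one flow and by the corresponding homotopy operator. Thus $1-\mathsf T=d\mathsf h+\mathsf hd$. Both move supports along the backward flow for at most unit time, so they extend to sections of $\cL$ over $Y\setminus\{y\}$. There we have locally finite sums
$$u=\sum_{a\ge0}\mathsf T^a\mathsf h\,du+d\sum_{a\ge0}\mathsf T^a\mathsf hu .$$
The $a$-th term of the first sum has norm at most $C^{a+1}\|du\|$, and it is supported in $\{r\le e^{-a/2}\}$. Replace $u$ by the component of the first sum that belongs to $Z$ and has form degree $k$. We may then assume that $t^{A-1/2}u\in L^2$ for some $A\ge4$. We use the weights built from this $A$.

Let $\mathcal K$ be the kernel of $\Delta_Z$ in form degree $k$. Let $u_\nu$ be the element of least norm in the closure of $u+\mathcal K+d\Omega^{k-1}_c(Z^\circ\setminus F,V_Z)$, for the norm $\|e^{\varphi_\nu}\varrho_\nu^{-1}\cdot\|$. Then $v_\nu=e^{\varphi_\nu}u_\nu$ satisfies
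$$\delta_\nu v_\nu=0,\qquad d_\nu v_\nu=e^{\varphi_\nu}du,\qquad e^{\varphi_\nu}\varrho_\nu^{-2}v_\nu\perp\mathcal K .$$
By Prop. \ref{key}, $\|Dv_\nu\|\le C(\|du\|+\|v_\nu\|)$. Suppose that $\|v_\nu\|$ were unbounded. By Prop. \ref{discrete}, a subsequence of $v_\nu/\|v_\nu\|$ would converge to a unit vector that is closed, coclosed and orthogonal to $\mathcal K$. This is impossible.

So a subsequence of $v_\nu$ converges to some $u'\in\Dom(d)$. Then $u-u'$ lies in the closure of $\mathcal K+d\cL_Z(Y\setminus F)$, for $L^2$ convergence on compact subsets of $Y\setminus F$. The space $d\cL_Z(Y\setminus F)$ has finite codimension in the Fr\'echet space of closed sections, because the quotient is $IH^*(Z\setminus F,V_Z)$. By the open mapping theorem it is closed, and so is its sum with $\mathcal K$. Adding an element of $\mathcal K$ to $u'$ proves \eqref{quot}.

By \eqref{quot} and Deligne's formula \cite{GM}, $\tau_{<n}\cL_Z\simeq\tau_{<n}R\jmath_*\jmath^*\cL_Z=IC_Z(V_Z)$. The cone $\mathcal C$ of $\tau_{<n}\cL_Z\to\cL_Z$ is supported on $F$ and lives in degrees $\ge n$. We must show that it is acyclic. Let $\mathsf H^k$ be the global cohomology of $\cL_Z$, which is the space of harmonic $k$-forms. Then $IH^k=\mathsf H^k$ for $k<n$. By Poincar\'e duality and by $*$, the two spaces have equal dimensions for $k>n$. By the long exact sequence, it suffices to prove that $IH^k\to\mathsf H^k$ is onto for $k\ge n$.

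The image of this map contains the classes of the closed forms supported in $Y\setminus F$. Let $h\in\mathsf H^k$ be orthogonal to all of them. By the Hahn--Banach theorem, $*\bar h$ lies in the closure of $d\cL_Z(Y\setminus F)$, so it is exact over $Y\setminus F$. It has form degree $2n-k\le n$, and in these degrees restriction to $Y\setminus F$ is injective on cohomology by \eqref{quot}. Hence $h=0$.
\end{proof}

\begin{prop}\label{gap}
We have $\inf_{0<s\le1}\mu_1(s)>0$.
\end{prop}

\begin{proof}
By Props. \ref{discrete} and \ref{IC}, $\ker\Delta=H_F\oplus\bigoplus_{Z\in\cZ_+}IH^*(Z,V_Z)$. By \eqref{B}, $B$ preserves this space and
$$\Tr(B^2|_{\ker\Delta})=T:=\sum_{Z\in\cZ}\sum_k(k-\dim Z)^2\dim IH^k(Z,V_Z).$$
Let $L_Y$ and $L_M$ be the actions of $f^*\omega_Y$ and $\omega_M$ on $H^*(M)$. The compression of $B_s$ to harmonic forms is $\bar B_s=[L_Y,\Lambda(L_Y+sL_M)]$. Here $\Lambda(\cdot)$ denotes the dual Lefschetz operator, which depends continuously on an operator satisfying hard Lefschetz. We claim that $\Tr\bar B_s^2\to T$.

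Use \eqref{dec} to write $H^*(M)=\bigoplus IH^k(Z,V_Z^\ell)$. Give this summand the weights $w=k-\dim Z$ and $w'=\ell+\dim Z-m$. Then $w+w'$ is the degree minus $m$, and $w'$ is the perverse degree. The operator $L_Y$ preserves $w'$, while $L_M$ raises it by at most $2$. Let $L_M^0$ be the component of $L_M$ that raises it by $2$. By \cite[Th. 2.1.4]{dCM}, the commuting operators $L_Y$ and $L_M^0$ satisfy hard Lefschetz for $w$ and $w'$ respectively. So they belong to two commuting $\mathfrak{sl}_2$-triples.

Conjugation by $s^{-w'/2}$ fixes $L_Y$, and it turns $sL_M$ into an operator that tends to $L_M^0$. Hence a conjugate of $\bar B_s$ tends to $[L_Y,\Lambda(L_Y+L_M^0)]=w$. This proves the claim.

Consider the subspace $H^0\subset\ker\Delta$ of limits of harmonic forms. We have shown that the compression of $B$ to $H^0$ has the same Hilbert--Schmidt norm as $B|_{\ker\Delta}$. Therefore $B=0$ on $\ker\Delta\ominus H^0$. We saw in the proof of Prop. \ref{discrete} that $\mu_1(s)$ has a limit. Suppose that the limit is zero. Then the vectors $u,v$ obtained from \eqref{flow} lie in $\ker\Delta\ominus H^0$, so $s\mu_1'/\mu_1\to-1$. Thus $\mu_1$ increases as $s$ decreases to zero, which is a contradiction.
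\end{proof}

\begin{prop}\label{points}
Let $y\in F$. Then $\dim1_{\{y\}}H=\dim V_y$. If $U$ is a small ball around $y$, every $u\in1_{\{y\}}H$ can be written as $P[u_j]$, where the $u_j$ are closed and supported in $f^{-1}(\overline U)$, and $\lim\|u_j\|\le C\|u\|$. The constant does not depend on $U$, $(s_j)$ or $\mathcal U$.
\end{prop}

\begin{proof}
Let $U\Subset U_1$ be small concentric balls. Then $M_U=f^{-1}(\overline U)$ is a compact manifold with smooth boundary. The forms in the domain of $d$ that are supported in $M_U$ make up its de Rham complex with relative boundary conditions. This complex has discrete spectrum, and its cohomology is $H^*_c(f^{-1}U)$. Let $\mathcal E\subset\mathbf H$ consist of the classes $[u_j]$ such that $u_j$ is a combination of eigenforms of the relative Laplacian with eigenvalues at most $\epsilon_j$, for some $\epsilon_j\to0$.

We claim that the map $\mathcal E\to H^*_c(U_1,\cL)$ given by $P$ is injective. If $P[u_j]$ is exact, then by Prop. \ref{admissible} and \eqref{cut} we have $u_j=a_j+db_j$, with $a_j\to0$, $b_j$ bounded, and supports in $f^{-1}(U_1)$. For small $s$, the backward flow of the field of Prop. \ref{fields}(2) preserves $M_U$, and after a fixed time it carries $f^{-1}(U_1)$ into $M_U$. Let $\mathsf T_j$ and $\mathsf h_j$ be the pull-back and the homotopy operator of the forward flow for that time. Then
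$$u_j=(\mathsf T_ja_j+\mathsf h_jdu_j)+d(\mathsf T_jb_j+\mathsf h_ju_j).$$
The first term tends to zero. The second is the differential of a bounded element of the relative complex. Taking the inner product with $u_j$ shows that $u_j\to0$, which proves the claim.

By Props. \ref{discrete} and \ref{IC}, $\cL$ and $Rf_*\C_M$ differ at most in their summands supported on $F$. Hence, with $e_y=\dim1_{\{y\}}H-\dim V_y$,
$$\dim H_c^*(f^{-1}U)\le\dim\mathcal E\le\dim H^*_c(U_1,\cL)=\dim H_c^*(f^{-1}U)+e_y .$$
So $e_y\ge0$. On the other hand $\sum_{y\in F}e_y=\dim\ker\Delta-\dim H^*(M)$, which is zero by Prop. \ref{gap}. Thus $e_y=0$ and $\dim\mathcal E=\dim H^*_c(f^{-1}U)$. The last equality says that the first positive eigenvalue of the relative Laplacian does not tend to zero.

Now write $u=[u_j]$ with $du_j\to0$. Since $u$ is supported at $y$, we may cut $u_j$ off inside $M_U$ without changing these properties. The coexact part of $u_j$ in the relative complex then tends to zero, and we remove it. This proves the last claim with $C=1$ under \eqref{aux}. In general $C$ is a quasi-isometry constant.
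\end{proof}

We drop the assumption \eqref{aux} and conclude the induction.

\begin{proof}[Proof of Th. \ref{limit}]
In view of Props. \ref{away} and \ref{stokes}--\ref{gap}, it remains to treat $V_y$ for $y\in F$. The space $H_y:=1_{\{y\}}H$ is a polarized Hodge--Lefschetz structure of dimension $m$, on which $L$ is the action of $s\omega_M$. Choose an orthonormal basis $u^a$ of $H_y$ consisting of elements of pure degree, with representatives $u_j^a$ as in Prop. \ref{points}. Let $\kappa_j:H_y\to V_y$ send $u^a$ to the class of $u_j^a$. Then
$$Q(\kappa_ju^a,\kappa_ju^b)=\int_M u_j^a\wedge u_j^b\to Q(u^a,u^b).$$
Since the dimensions agree, $\kappa_j$ is an isomorphism for all $j$ in a set of $\mathcal U$.

Let $w_j$ be a bounded sequence of closed forms with classes in $W_y$, and let $c_j\in V_y$ be their restrictions. Pairing with the $u_j^a$ gives
\begin{equation}\label{kappa}
\lim\kappa_j^{-1}c_j=1_{\{y\}}P[w_j].
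\end{equation}
Apply this to $s_j\omega_M\wedge u_j^a$, to $\overline{u_j^a}$, and to the $(p,q)$-components of the harmonic projection of $u_j^a$. The classes of these components lie in $W_y$, because $W_y$ is a Hodge substructure. By Prop. \ref{gap} the harmonic projections represent $u^a$. We conclude that the pull-back by $\kappa_j$ of the structure $(V_y,s_jL_V,Q)$, with its bigrading and conjugation, converges to the structure of $H_y$.

Hard Lefschetz and positivity are open conditions. So $V_y$ is polarized, and $\kappa_j$ is asymptotically an isometry for the Hodge metric defined by $s_jL_V$. Multiplication by $s_j^{(m-\ell)/2}$ on $V^\ell_y$ is an isomorphism $\sigma_j:(V_y,s_jL_V,Q)\to(V_y,L_V,Q)$. Hence $\lim\sigma_j\kappa_j$ exists and is an isomorphism of polarized structures. We define $\iota$ on $V_y$ as its inverse. This completes (1) and (2).

If $c_s$ is a concentrating family for $c$, then \eqref{kappa} gives $P[c_{s_j}]=\lim(\sigma_j\kappa_j)^{-1}c=\iota c$. To construct such a family, fix a small ball $U$. Let $N_U(s)$ be the infimum of the norms of the closed forms supported in $f^{-1}(\overline U)$ whose class restricts to $s^{(\ell-m)/2}c$. Linear combinations of the $u_j^a$ show that $\lim N_U(s_j)\le C\|c\|$, for every $(s_j)$ and $\mathcal U$. Therefore $\limsup_{s\to0}N_U(s)\le C\|c\|$, with $C$ independent of $U$. Letting $U$ shrink slowly as $s\to0$ gives a concentrating family.
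\end{proof}

\begin{proof}[Proof of Th. \ref{main}]
By Th. \ref{limit}, for every $(s_j)$ and $\mathcal U$ the operator $\Delta$ is unitarily equivalent to $\Delta_0$, compatibly with the bigrading and with $C(Y)$. So $\Delta_0$ preserves the bidegree and has discrete spectrum, and $\lim\lambda_k(s_j)=\lambda_k(0)$. This gives the convergence of the eigenvalues. The dimension of the kernel follows from Th. \ref{limit}(4).

For the last statement put $\eta_k=\iota^{-1}[\eta_k(s_j)]$. The asserted limits hold along $\mathcal U$. Since $C(Y)$ is separable, a diagonal argument gives a subsequence along which they hold in the ordinary sense.
\end{proof}

We continue with the heat operators. The missing ingredient is a uniform bound on the number of eigenvalues.

\begin{prop}\label{count}
There is $C$ such that $\rk\Pi_s^\lambda\le(2+\lambda)^C$ for all $s\in(0,1]$ and $\lambda\ge0$.
\end{prop}

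\begin{proof}
We use induction on $m$. Say that a compact set $K\subset Y$ is \emph{good} if the following holds for small $s$ and all $\epsilon\le1/2$. The forms $u\in\Dom(d)$ supported in $f^{-1}(K)$ contain a subspace of codimension at most $\epsilon^{-C}$ on which
\begin{equation}\label{good}
u=a+db,\qquad\|a\|+\|b\|\le\epsilon(\|u\|+\|du\|).
\end{equation}
By induction the eigenvalue count of $\mathbb T\times M^0$ is uniformly polynomial. The Hodge decomposition then gives \eqref{good} on that manifold. By Cor. \ref{product}, \eqref{cut} and a partition of unity, every compact subset of $Y\setminus F$ is good.

We may assume that $\lambda$ is large. Put $\rho=\lambda^{-2}$ and fix a large constant $C_0$. If $\rho\le C_0\sqrt s$, the bound follows from $sg_1\le g_s\le g_1$ and Weyl's law for $g_1$. So assume $\rho\ge C_0\sqrt s$. Let $r$ be a Lipschitz function on $Y$, positive outside $F$, that equals $|z-y|$ near each $y\in F$. In time $O(\log(1/\rho))$, the flows of Prop. \ref{fields}(2) carry $f^{-1}\{r\ge\rho\}$ into the preimage of a fixed compact subset of $Y\setminus F$. Their bi-Lipschitz constants are at most $\rho^{-C}$. So \eqref{good} holds for forms supported over $\{r\ge\rho\}$, with codimension at most $(\epsilon\rho)^{-C}$.

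Let $u$ lie in the range of $\Pi_s^\lambda$. Let $\psi$ vanish for $r\le\rho$, equal $1$ for $r\ge2\rho$, and satisfy $|d\psi|\le C/\rho$. Apply \eqref{good} to $\psi^2u$, with $\epsilon$ a large power of $\rho$, and take the inner product with $u$. On a subspace of codimension at most $\lambda^C$ we obtain $\|\psi u\|\le\rho\|u\|$. Let $\chi$ be a cut-off function at a point $y\in F$, equal to $1$ for $r\le2\rho$ and to $0$ for $r\ge4\rho$. On the same subspace,
\begin{equation}\label{energy}
\|d(\chi u)\|+\|d^*(\chi u)\|\le C\sqrt\lambda\,\|u\| .
\end{equation}

We now magnify the point $y=0$. Consider the Fubini--Study forms $\omega^\tau=i\partial\db\log(\tau^2+|z|^2)$ and the K\"ahler forms $f^*\omega^\tau+s\rho^{-2}\omega_M$, for $\rho\le\tau\le1$. At $\tau=1$ the eigenvalue $\mu_1$ is bounded below, by Th. \ref{limit}(4). We have
$$\tau\partial_\tau\omega^\tau=i\partial\db\frac{2\tau^2}{\tau^2+|z|^2}.$$
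This potential is smooth on $\mathbb{P}^N$, and by scaling its gradient for $\omega^\tau$ is bounded independently of $\tau$. Lemma \ref{variation} and \eqref{DF2} give $|\tau\partial_\tau\mu_1^{-1/2}|\le C$. After rescaling, the K\"ahler form $\tilde\omega=\rho^2f^*\omega^\rho+s\omega_M$ therefore satisfies $\mu_1^{-1/2}\le C\rho\log(1/\rho)$. Over $\{|z|\le4\rho\}$ it is uniformly equivalent to $\omega_s$.

Impose $\dim H^*(M)$ further conditions, so that $\chi u$ is $\tilde\omega$-orthogonal to the $\tilde\omega$-harmonic forms. Then $\chi u=a+db$, where the $\tilde\omega$-norms of $a$ and $b$ are at most $C\rho\log(1/\rho)\sqrt\lambda\,\|u\|$. Take the $g_s$-inner product with $\chi u$ and use \eqref{energy}. This gives
$$\|\chi u\|^2\le C\lambda\rho\log(1/\rho)\|u\|^2 .$$
Do this at every point of $F$. Together with $\|\psi u\|\le\rho\|u\|$, it forces $u=0$ when $\lambda$ is large. Hence $\rk\Pi^\lambda_s\le\lambda^C$.
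\end{proof}

\begin{proof}[Proof of Th. \ref{heat}]
The trace on $M$ is $\sum_ke^{-t\lambda_k(s)}\langle(\varphi\circ f)\eta_k(s),\eta_k(s)\rangle$. By Prop. \ref{count} its tails are small, uniformly in $s$ and in $t\ge t_0$. By Th. \ref{main}, every sequence $s_j\to0$ has a subsequence along which each term converges to the corresponding term for $\Delta_0$, or to zero if $\lambda_k(0)=\infty$. This convergence is uniform on $[t_0,\infty)$, because each $\lambda_k(s)$ is either identically zero or bounded away from zero. The same argument applies to $\sum_{\lambda_k(s)>0}\lambda_k(s)^{-x}$ when $\mathrm{Re}\,x$ is large, uniformly on compact sets.
\end{proof}

In Th. \ref{heat}, uniform convergence of the zeta functions on the half-plane is meant in this sense, that is, on its compact subsets.

\section{Examples and applications}

We first return to the question of \cite{Bei}. Let $X\subset\mathbb{P}^N$ be an irreducible variety with the Fubini--Study metric, and let $f:M\to X$ be a projective resolution. Then $X\in\cZ$ and $V_X=\C$, so $\Delta_X$ is the $L^2$ Hodge Laplacian of $\reg(X)$. Recall that $f$ is \emph{small} if, for every $k>0$, the set of points with fibre of dimension at least $k$ has codimension greater than $2k$.

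\begin{cor}\label{small}
Let $f:M\to X$ be a projective resolution.
\begin{enumerate}
\item In every bidegree the limit of the spectrum of $\Delta_s$ contains the spectrum of $\Delta_X$, with multiplicities.
\item The two agree in bidegree $(p,q)$ whenever $p$ or $q$ belongs to $\{0,m\}$.
\item They agree in all bidegrees if and only if $f$ is small.
\end{enumerate}
\end{cor}

\begin{proof}
The first statement is part of Th. \ref{main}. For the second, let $Z\ne X$ be a support and let $y\in Z^\circ$. Then $f^{-1}(y)$ is nowhere dense in the slice $M'$, which has dimension $m'=m-\dim Z$. A nonzero holomorphic form on $M'$ is not exact on a dense Zariski open set \cite{Del}. So $W_y$, and hence $V_Z$, has no component of type $(p,0)$ or $(0,q)$. By duality $V_Z$ has none with $p=m'$ or $q=m'$. Thus $Z$ contributes only to bidegrees with $1\le p,q\le m-1$.

Since all multiplicities are finite, the spectra agree in all bidegrees exactly when $\cZ=\{X\}$, that is, when $Rf_*\C_M=IC_X$. This holds for small resolutions \cite{GM}. Conversely, the cohomology sheaf of $IC_X$ in degree $2k>0$ is supported in codimension greater than $2k$, while $H^{2k}(f^{-1}(y))\ne0$ whenever $\dim f^{-1}(y)\ge k$.
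\end{proof}

Part (2) explains why no additional eigenvalues appear for the canonical bundle. They do appear in the simplest examples. Let $f:M\to Y$ be the blow-up of a projective manifold along a connected submanifold $Z$ of codimension $c\geq 2$. The supports are $Y$ and $Z$, and $V_Z$ is the sum of trivial local systems of rank one and of types $(a,a)$, for $1\le a\le c-1$. Counting multiplicities, Th. \ref{main} reads
$$\lim_{s\to0}\spec^{p,q}(M,g_s)=\spec^{p,q}(Y)\sqcup\bigsqcup_{a=1}^{c-1}\spec^{p-a,q-a}(Z).$$

As a collapsing example, let $f:M\to Y$ map a surface onto a curve, with connected fibres. The curve $Y$ is a support, with $V_Y^\ell=R^\ell f_*\C$ over the regular values. The other supports are the points with reducible fibre. So the limit spectrum consists of two copies of the spectrum of $Y$, the spectrum of the $L^2$ Laplacian of $R^1f_*\C$ with its Hodge metric, and finitely many zeros. A fibre with $e$ components contributes $e-1$ of these zeros, in bidegree $(1,1)$. No positive limit eigenvalue comes from forms that concentrate at a singular fibre.

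Finally, the supports and the ranks in the decomposition theorem can be read from heat kernels of smooth metrics. Let $K_s(t,x,x')$ be the heat kernel of $\Delta_s$ on forms of all degrees.

\begin{cor}
For every $t>0$ the measures $f_*\big(\mathrm{tr}\,K_s(t,x,x)\dvol_{g_s}\big)$ converge weakly, as $s\to0$, to
$$\sum_{Z\in\cZ}k_Z(t,\cdot)\dvol_Z .$$
Here $k_Z(t,\cdot)$ is smooth and positive on $Z^\circ$, and $(\pi t)^{\dim Z}k_Z(t,y)\to\rk V_Z$ as $t\to0$ for each $y\in Z^\circ$.
\end{cor}

\begin{proof}
Apply Th. \ref{heat}, and let $k_Z$ be the pointwise trace of the heat kernel of $\Delta_Z$. By finite propagation speed, this kernel has the usual small time expansion at the points of $Z^\circ$. Its leading term is $(4\pi t)^{-n}4^n\rk V_Z$, where $n=\dim Z$. Finally $k_Z(t,y)=\sum_ke^{-t\lambda_k}|\eta_k(y)|^2$, where the sum runs over an eigenbasis of $\Delta_Z$. This is positive for small $t$, hence for all $t$.
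\end{proof}

\end{document}
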